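\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\mf{\mathfrak}
\def\mc{\mathcal}
\def\ve{\varepsilon}
\def\bs{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}

\title{Kakutani equivalence of horospherical actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify, up to Kakutani (bi-Lipschitz orbit) equivalence, the actions of a maximal unipotent subgroup of a simple Lie group $G$ on the finite volume quotients of $G$, for all but three groups $G$. For $SL(2,\R)$ these are the horocycle flows, which M.~Ratner showed to be all equivalent. We prove that the same holds for $SO(n,1)$, $SU(n,1)$ and $SL(3,\R)$. For every other $G$, except possibly $SL(3,\C)$, $Sp(4,\R)$ and $Sp(4,\C)$, the opposite is true: each equivalence is algebraic up to a displacement along orbits, and the equivalence class determines the lattice. The rigidity comes from a geometric theorem: a quasi-isometry of a rigid Carnot group differs from an automorphism by an error with a power saving.
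\end{abstract}

\section{Introduction}

Two measure preserving actions of a group may be compared through their orbits alone, or through their orbits together with the geometry that the group induces on them. For amenable groups the first comparison carries no information. Any two free ergodic actions of $\R^d$, $d\ge2$, are even orbit equivalent by a map which is smooth on orbits \cite{Rud}. The second comparison, in which the maps between orbits are uniformly bi-Lipschitz, is \emph{Kakutani equivalence}. It was developed for flows in \cite{Kat,ORW}, and in higher dimension in \cite{FN,dJR}.

For unipotent flows on semisimple quotients the theory is now complete. M.~Ratner proved that all horocycle flows are equivalent to a linear flow on the torus, or \emph{standard} \cite{Rat78}, and that their Cartesian squares are not \cite{Rat79}. A.~Kanigowski, K.~Vinhage and D.~Wei \cite{KVW} showed that a unipotent flow is standard exactly when it is the horocycle flow of an $SL(2,\R)$ factor. They asked whether the remaining flows remember their lattices. E.~Lindenstrauss and D.~Wei \cite{LW} proved that they do, and H.-H.~Nguyen and D.~Wei \cite{NW} extended this beyond semisimple groups. The corresponding study of abelian unipotent groups of higher dimension was begun in \cite{KKVW}.

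For flows, then, flexibility occurs precisely when the acting group is horospherical. The reason is geometric. Two generic horocycles become close after renormalization at infinitely many scales, and at each such scale they can be matched by a M\"obius map. These local matchings exist for every horospherical group $N$. One might therefore expect horospherical actions to form the standard class in all dimensions.

We show that this is true for abelian and Heisenberg groups, and false for the maximal unipotent subgroups of almost all other simple groups. What decides the matter is whether the local matchings can be glued. When $N$ has compactly supported contact vector fields they can be. When $N$ is rigid in the sense of P.~Pansu, the geometry of a single orbit already forces an arbitrary measurable equivalence to satisfy a power saving estimate. For horocycle flows, Ratner \cite{Rat86} needed a H\"older time change to obtain such an estimate. Here it is automatic, and it leads to algebraic rigidity. In rank one the resulting dichotomy is the same as in Pansu's theorem on quasi-isometries \cite{Pan}, with real and complex hyperbolic spaces on one side and quaternionic and Cayley ones on the other.

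\subsection{Statement of Main Results}

Throughout, $G$ is a connected noncompact simple Lie group with trivial center, $\mf g$ is its Lie algebra, and lattices are not assumed to be cocompact. Subgroups of $G$ act on $\Gamma\bs G$ by right translations, preserving the Haar probability measure. Kakutani equivalence is defined in Definition \ref{def:kak}.

\begin{theorem}\label{th:main}
Let $N$ be a maximal unipotent subgroup of $G$ and let $\Gamma_1,\Gamma_2$ be lattices in $G$.
\begin{enumerate}[(i)]
\item If $\mf g$ is $\mf{so}(n,1)$, $\mf{su}(n,1)$ or $\mf{sl}(3,\R)$, then the actions of $N$ on $\Gamma_1\bs G$ and $\Gamma_2\bs G$ are Kakutani equivalent.
\item Suppose that $\mf g$ is none of these, and none of $\mf{sl}(3,\C)$, $\mf{sp}(4,\R)$, $\mf{sp}(4,\C)$. Let $\psi$ be a Kakutani equivalence between the two actions. Then there are $g_0\in G$ and an automorphism $\Theta$ of $G$ preserving $N$, such that $g_0\Theta(\Gamma_1)g_0^{-1}=\Gamma_2$ and
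\[
\psi(\Gamma_1g)\in\Gamma_2\,g_0\Theta(g)N\qquad\text{for almost every }g.
\]
\end{enumerate}
\end{theorem}

Conversely, an automorphism taking $\Gamma_1$ to $\Gamma_2$ induces an equivalence, since all maximal unipotent subgroups are conjugate. With Mostow--Prasad--Margulis rigidity we obtain the following answer to the horospherical version of Question 1 of \cite{KVW}.

\begin{corollary}
In case (ii) the two actions are Kakutani equivalent if and only if $\Gamma_1$ and $\Gamma_2$ are isomorphic. This applies to $\mf{sl}(n,\R)$ for $n\ge4$, to $\mf{sp}(n,1)$ for $n\geq2$, and to all exceptional Lie algebras.
\end{corollary}

Both halves of Theorem \ref{th:main} are cases of results on general horospherical subgroups.

\begin{theorem}\label{th:flex}
Let $N$ be $\R^d$ or a real Heisenberg group, realized as a horospherical subgroup of simple groups $G_1$ and $G_2$. Then the actions of $N$ on any two finite volume quotients $\Gamma_1\bs G_1$ and $\Gamma_2\bs G_2$ are Kakutani equivalent. The bi-Lipschitz constant can be taken arbitrarily close to $1$.
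\end{theorem}

For $N=\R$ this is Ratner's theorem. The case $N=\R^d$ lies in the setting of \cite{KKVW}, and we claim no priority for it.

A Carnot group is called \emph{rigid} if all its bi-Lipschitz homeomorphisms are affine and its contact vector fields form a finite dimensional space (see Section \ref{sec:contact}).

\begin{theorem}\label{th:rigid}
Let $N$ be a horospherical subgroup of $G$. Suppose that $N$ is rigid and that all its contact vector fields come from $\mf g$. Then the conclusion of Theorem \ref{th:main}(ii) holds.
\end{theorem}

The main step in its proof involves no dynamics. Below, $d$ is the Carnot--Carath\'eodory metric and $|n|=d(e,n)$.

\begin{theorem}\label{th:qi}
Let $N$ be a rigid Carnot group of step $\iota$, and put $\eta=\frac1{3\iota}$. For every $K$ there is $C$ with the following property. For each $K$-quasi-isometry $F$ of $N$ there is a graded automorphism $\Phi$ such that
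\[
d\big(F(m)^{-1}F(mn),\,\Phi(n)\big)\le C(1+|n|)^{1-\eta}\qquad\text{for all }m,n\in N .
\]
\end{theorem}

The error need not be bounded, because one can shear $N$ along its center by a Lipschitz function on the abelianization. Pansu's theory gives an error $o(|n|)$, with an automorphism which may depend on the scale. The uniqueness of $\Phi$ and the power saving appear to be new.

Theorem \ref{th:qi} applies to all actions of $N$. The automorphism attached to an orbit does not depend on the base point, so ergodicity gives the next statement.

\begin{corollary}\label{cor:all}
Let $N$ be a rigid Carnot group, and let $\psi(xn)=\psi(x)F_x(n)$ be a Kakutani equivalence between two free ergodic actions of $N$. Then there are a graded automorphism $\Phi$ and a constant $C$ such that $d(F_x(n),\Phi(n))\le C(1+|n|)^{1-\eta}$ for almost every $x$ and all $n$.
\end{corollary}

For general nilpotent groups and integrable cocycles, T.~Austin \cite{Aus} and M.~Cantrell \cite{Can} proved versions of this with an error $o(|n|)$ in probability.

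We leave two questions open.

\textbf{Question 1.} What happens for $\mf{sl}(3,\C)$, $\mf{sp}(4,\R)$ and $\mf{sp}(4,\C)$? Their maximal unipotent subgroups have infinite dimensional spaces of contact vector fields but no compactly supported ones, so neither of our arguments applies.

\textbf{Question 2.} Does Theorem \ref{th:main}(ii) hold for orbit equivalences whose cocycles are only in $L^p$, and for which $p$?

\subsection{A Reader's Guide}

Sections \ref{sec:kak} and \ref{sec:prelim} recall the ergodic and the geometric background. Section \ref{sec:defs} introduces splitting times, and Section \ref{sec:orb} proves the estimates on nearby orbits used in both halves of the dichotomy. In Section \ref{sec:main} we reduce Theorem \ref{th:main} to the other three theorems, and deduce Theorem \ref{th:rigid} from Theorem \ref{th:qi}. Theorems \ref{th:qi} and \ref{th:flex} are proved in Sections \ref{sec:qi} and \ref{sec:flex}, which are independent of each other. The Appendix verifies that the groups in Theorem \ref{th:main}(ii) are rigid.

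Several ideas are borrowed. Sorting close pairs by their splitting scale comes from \cite{KVW}, and renormalizing an equivalence comes from \cite{Rat86,LW}. The blow-up in Section \ref{sec:qi} follows the pattern of L.~Simon's proof of the Schauder estimates \cite{Sim}. Section \ref{sec:flex} combines Ratner's matching \cite{Rat78} with a covering argument in the style of \cite{OW} and the category method of R.~Burton and A.~Rothstein \cite{BR}.

\section{Preliminaries on Kakutani Equivalence}\label{sec:kak}

Let $N$ be a simply connected nilpotent Lie group with a left invariant Riemannian metric and Haar measure $\vol$. We consider free ergodic right actions of $N$ on standard probability spaces.

\begin{definition}\label{def:kak}
A \emph{Kakutani equivalence} between actions on $(X_1,\mu_1)$ and $(X_2,\mu_2)$ is a Borel bijection $\psi$ between invariant conull sets such that:
\begin{enumerate}[(a)]
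\item $\psi_*\mu_1$ is equivalent to $\mu_2$, and $\psi$ maps orbits onto orbits;
\item for some $K$, all the maps $F_x:N\to N$ defined by $\psi(xn)=\psi(x)F_x(n)$ are $K$-bi-Lipschitz for the Riemannian metric.
\end{enumerate}
\end{definition}

For $N=\R$ and increasing $F_x$ this gives the usual equivalence relation. Indeed, an integrable time change is cohomologous to one which is bounded above and below (see \cite{LW}).

The maps $F_x$ satisfy $F_{xm}(n)=F_x(m)^{-1}F_x(mn)$. Put $J(x)=\Jac F_x(e)$, which exists almost everywhere and is bounded above and below. A change of variables along orbits shows that $\psi_*(J\mu_1)$ is $N$-invariant. It is therefore a multiple of $\mu_2$, and
\begin{equation}\label{eq:density}
\psi_*\mu_1\le C\mu_2 .
\end{equation}

\section{Preliminaries on Carnot Groups and Homogeneous Spaces}\label{sec:prelim}

The letters $C$ and $c$ denote positive constants which may change from line to line.

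\subsection{Carnot Groups}

A \emph{Carnot group} is a simply connected Lie group $N$ whose Lie algebra has a grading $\mf n=\mf n_1\oplus\dots\oplus\mf n_\iota$ and is generated by $\mf n_1$. The dilation $\delta_R$ is the automorphism acting on $\mf n_j$ by $R^j$. Fix a Euclidean norm $\|\cdot\|$ on $\mf n$ for which the layers are orthogonal.

The left invariant Carnot--Carath\'eodory metric $d$ is multiplied by $R$ under $\delta_R$. It is quasi-isometric to the Riemannian metric, and $|\exp Y|\asymp\max_j\|Y_j\|^{1/j}$. We write $B(m,R)$ for its closed balls and $B=B(e,1)$. We have $\vol B(m,R)=R^Q\vol B$, where $Q$ is the homogeneous dimension.

A map $n\mapsto n_0\Phi(n)$, with $\Phi$ a graded automorphism, is called \emph{affine}. The affine maps form a Lie group $\Aff(N)$.

\subsection{Contact Vector Fields}\label{sec:contact}

We identify $\mf n$ with the left invariant vector fields, and an arbitrary vector field with a function $w:N\to\mf n$. The field $w$ is \emph{contact} if
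\begin{equation}\label{eq:contact}
Xw+[X,w]\in\mf n_1\qquad\text{for all }X\in\mf n_1 ,
\end{equation}
where the bracket is taken pointwise in $\mf n$. This says that the flow of $w$ preserves the horizontal distribution. The field is \emph{homogeneous of degree} $j$ if $\delta_{1/R}w(\delta_Rn)=R^jw(n)$.

\begin{definition}
A Carnot group $N$ is \emph{rigid} if
\begin{enumerate}
\item[(R1)] every bi-Lipschitz homeomorphism of $(N,d)$ is affine;
\item[(R2)] the smooth contact vector fields on $N$ form a finite dimensional space.
\end{enumerate}
\end{definition}

Under (R2) the contact fields form the Tanaka prolongation of $\mf n$ \cite{Tan}, \cite[\S2]{Yam}. Each of them is a finite sum of homogeneous contact fields of integer degrees. Those of degree at most $0$ span the Lie algebra of $\Aff(N)$, and we call the elements of this algebra \emph{affine fields}.

Under (R2), a locally integrable solution of \eqref{eq:contact} in the sense of distributions is smooth. Indeed, its left convolutions with test functions are smooth solutions, and they lie in a fixed finite dimensional space.

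\subsection{Horospherical Subgroups}

A \emph{horospherical subgroup} $N$ of $G$ is the unipotent radical of a proper parabolic subgroup. There is a grading $\mf g=\bigoplus_{|i|\le\iota}\mf g_i$ such that $\mf n=\bigoplus_{i>0}\mf g_i$ is generated by $\mf g_1$. Thus $N$ is a Carnot group.

Let $a_s$ be the one parameter subgroup for which $\Ad(a_s)$ acts on $\mf g_i$ by $e^{is}$, so that $a_sna_{-s}=\delta_{e^s}n$. Let $P^-$ be the opposite parabolic subgroup, with Lie algebra $\mf p^-=\bigoplus_{i\le0}\mf g_i$, and let $N^-$ be its unipotent radical. The groups $N$ and $N^-$ generate $G$.

The group $N$ embeds as an open dense orbit in $G/P^-$, so $\mf g$ acts on $N$ by contact vector fields. For $g$ close to $e$ and $n\in B(e,2)$, define $m_g(n)\in N$ and $q_g(n)\in P^-$ by
\begin{equation}\label{eq:mobius}
n\,q_g(n)=g\,m_g(n).
\end{equation}
Then $q_g(n)\to e$ uniformly as $g\to e$. We call $m_g$ a \emph{M\"obius map}.

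Suppose that all contact fields on $N$ come from $\mf g$. A graded automorphism of $N$ acts on the contact fields, so it extends to a graded automorphism of $\mf g$. It therefore extends to an automorphism of $G$ which fixes each $a_s$.

\begin{theorem}[Yamaguchi {\cite[Theorems 5.2 and 5.3]{Yam}}]\label{th:yam}
Let $N$ be a maximal unipotent subgroup of $G$. All contact vector fields on $N$ come from $\mf g$, unless $\mf g$ is one of $\mf{so}(n,1)$, $\mf{su}(n,1)$, $\mf{sl}(3,\R)$, $\mf{sl}(3,\C)$, $\mf{sp}(4,\R)$, $\mf{sp}(4,\C)$.
\end{theorem}

The following is proved in the Appendix.

\begin{proposition}\label{prop:liouville}
If $\mf g$ is not one of these algebras, then $N$ satisfies (R1).
\end{proposition}

In rank one this is Pansu's theorem \cite{Pan}. For $\mf{sl}(n)$ it follows from a much stronger local theorem of B.~Kleiner, S.~M\"uller and X.~Xie \cite{KMX}. Smooth maps are treated in \cite{CDKR}.

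\subsection{Metrics and Measures}

We give $G$ a left invariant Riemannian metric, and $X=\Gamma\bs G$ the induced metric $d_X$ and the Haar probability measure $\mu$. In a product of group elements, $O(r)$ stands for an element of $G$ at distance at most $Cr$ from $e$. Let $\inj(x)$ be the supremum of the radii of the balls around $0\in\mf g$ on which $Y\mapsto x\exp Y$ is injective. We use three standard facts.
\begin{itemize}
\item The actions of $N$ and of $a_1$ on $X$ are mixing, by the Howe--Moore theorem.
\item The action of $N$ is essentially free. For $\gamma\ne e$ the condition $g^{-1}\gamma g\in N$ defines a proper analytic subset of $G$, because $G$ is simple.
\item We have $\mu\{\inj<r\}\le Cr^c$, by reduction theory.
\end{itemize}

\section{Some additional definitions}\label{sec:defs}

Let $\eta=\frac1{3\iota}$ and $\kappa=\eta/2$. For $Y\in\mf g$ write $Y=Y^++Y^-$ with $Y^+\in\mf n$ and $Y^-\in\mf p^-$. We take the spaces $\mf g_i$ to be orthogonal. Then $\|\Ad(a_{-s})Y^-\|$ is nondecreasing in $s$.

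\begin{definition}[Splitting time]
If $Y^-\neq0$, let $S(Y)$ be the unique $s\in\R$ with $\|\Ad(a_{-s})Y^-\|=e^{-\kappa s}$. If $Y\in\mf n$, put $S(Y)=\infty$. A pair $y,y'\in X$ \emph{splits at time} $t\in\mathbb N$ if $y'=y\exp Y$ for some $Y$ with $\|Y\|\le1$ and $t\le S(Y)<t+1$.
\end{definition}

Note that $S(Y)\to\infty$ as $Y\to0$. Moreover, for $s\geq0$,
\begin{equation}\label{eq:close}
\|Y\|\le1,\quad S(Y)\ge s\quad\Longrightarrow\quad a_{-s}\exp(Y)\,a_s=O(e^{-\kappa s}).
\end{equation}

\begin{definition}[Straight maps]
A measurable map $y:B(m,e^t)\to X$ is \emph{$t$-straight} if
\[
y(m\,\delta_{e^t}n)\,a_t=y(m)\,a_t\,n\,O(e^{-\eta t})\qquad\text{for all }n\in B.
\]
\end{definition}

The implied constant here will be uniform in each application.

\begin{definition}[Block maps]
A \emph{block map} of size $r$ and cost $\ve$ is a diffeomorphism $f$ of $N$, given as a locally finite product of diffeomorphisms called \emph{blocks}. The blocks must have pairwise disjoint supports of diameter at most $r$, and $\|Df^{\pm1}-I\|\le\ve$ must hold in the left invariant frame. We say that $f$ is \emph{supported in} $P\subset N$ if all its blocks are.
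\end{definition}

\subsection{Summary of notations}
\begin{center}
\begin{tabular}{|l|l|}
\hline
$d$, $|n|$, $B(m,R)$ & Carnot--Carath\'eodory metric, norm and balls; $B=B(e,1)$\\ \hline
$\delta_R$, $a_s$ & Dilations of $N$, and the flow in $G$ which induces them\\ \hline
$m_g$, $q_g$ & M\"obius map and transverse displacement, see \eqref{eq:mobius}\\ \hline
$F_x$ & The map between orbits induced by an equivalence\\ \hline
$S(Y)$ & Splitting time of a displacement $\exp Y$\\ \hline
$\partial_rP$ & Points of $P$ within distance $r$ of $N\setminus P$\\ \hline
\end{tabular}
\end{center}

\section{Orbit divergence estimates}\label{sec:orb}

The first lemma holds for every horospherical subgroup. It says that two straight maps can rarely be close with a prescribed splitting time.

\begin{lemma}\label{lem:gap}
Let $y,y':B(m,e^t)\to X$ be $t$-straight, and suppose that $\inj(y(m)a_t)\ge e^{-\kappa t/2}$. Then the pair $y(n),y'(n)$ splits at time $t$ for at most a proportion $Ce^{-ct}$ of the points $n\in B(m,e^t)$.
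\end{lemma}

\begin{proof}
We may assume that $t$ is large. Put $p=y(m)a_t$ and $p'=y'(m)a_t$. Suppose that the pair splits at time $t$ at the point $m\,\delta_{e^t}n$, where $n\in B$. By straightness,
\[
p'\,n\,O(e^{-\eta t})=p\,n\,O(e^{-\eta t})\exp Y_n ,
\]
where $\|Y_n^+\|\le e^{-t}$ and $ce^{-\kappa t}\le\|Y_n^-\|\le e^{-\kappa t}$. Hence $p'=p\exp Z$ for some $Z\in\mf g$ with
\[
\|\Ad(n^{-1})Z-Y_n\|\le Ce^{-\eta t}.
\]
In particular $\|Z\|\asymp e^{-\kappa t}$. By the bound on the injectivity radius, $Z$ does not depend on $n$. So every $n$ under consideration satisfies $\|\Pi_Z(n)\|\le Ce^{-\eta t}$, where
\[
\Pi_Z(n)=(\Ad(n^{-1})Z)^+ .
\]

The map $\Pi_Z$ is a polynomial of bounded degree in $n$, and it is linear in $Z$. If it vanishes identically, then $Z\in\Ad(g)\mf p^-$ for all $g$ in the dense set $NP^-$, and so for all $g\in G$. The intersection of these subalgebras is a proper ideal, so $Z=0$. It follows that $\sup_B\|\Pi_Z\|\ge c\|Z\|\geq ce^{-\kappa t}$.

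The Brudnyi--Ganzburg inequality \cite{BG} shows that a polynomial of bounded degree is smaller than $\theta$ times its supremum on at most a proportion $C\theta^c$ of a ball. We apply it with $\theta=Ce^{-(\eta-\kappa)t}$.
\end{proof}

In the next two lemmas $N$ is abelian or a real Heisenberg group.

\begin{lemma}\label{lem:cutoff}
For all $\ve,\beta>0$ there is an open neighborhood $\mc U$ of $e$ in $G$ with the following property. Let $s\ge0$, $m\in N$ and $x'ma_s\in xma_s\,\mc U$. Then there is a diffeomorphism $f$ supported in $B(m,e^s)$, with $\|Df^{\pm1}-I\|\le\ve$, such that
\[
d_X(xn,x'f(n))\le\ve\qquad\text{for all }n\in B(m,(1-\beta)e^s).
\]
\end{lemma}

\begin{proof}
By a left translation we may assume that $m=e$. Write $x'a_s=xa_sg$. The map $m_g$ is the time one map of a contact vector field which tends to $0$, with all derivatives, as $g\to e$.

On an abelian group every vector field is contact. On a Heisenberg group the contact fields correspond bijectively to functions, their contact Hamiltonians. Multiply the field, or its Hamiltonian, by a cutoff function. The time one map of the new field is a contact diffeomorphism $f_0$ which is supported in $B$, equals $m_g$ on $B(e,1-\beta)$, and is $C^1$-close to the identity.

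Put $f=\delta_{e^s}f_0\delta_{e^{-s}}$. Since $Df_0$ preserves $\mf n_1$, its only possible off-diagonal block maps $\mf n_2$ to $\mf n_1$. Conjugation multiplies this block by $e^{-s}$. So $Df^{\pm1}$ is close to $I$, uniformly in $s$.

Finally, \eqref{eq:mobius} gives $x'f(\delta_{e^s}n)=x\,\delta_{e^s}n\cdot a_sq_g(n)a_{-s}$ for $n\in B(e,1-\beta)$. The last factor is uniformly close to $e$, because $q_g(n)\in P^-$ and $s\ge0$.
\end{proof}

\begin{lemma}\label{lem:match}
For every $\ve>0$ there are $r>0$ and a set $\mc E\subset X\times X$ with $\mu\times\mu(\mc E)<\ve$ such that the following holds. For all $x,x'\in X$ and every bounded Borel set $P\subset N$, there is a block map $f$ of size $r$ and cost $\ve$, supported in $P$, with
\begin{multline*}
\vol\{n\in P: d_X(xn,x'f(n))>\ve\}\\
\le\ve\vol P+\vol\partial_rP+\vol\{n\in P:(xn,x'n)\in\mc E\}.
\end{multline*}
\end{lemma}

\begin{proof}
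Let $\beta$ be small compared with $\ve$, and take $\mc U$ from Lemma \ref{lem:cutoff}. Call $s\in\mathbb N$ \emph{good} for a pair $(x,x')$ if $x'a_s\in xa_s\mc U$. Since $a_1\times a_1$ is ergodic, almost every pair has infinitely many good times.

Choose $k\ge1/\beta$ and finite intervals $I_1<\dots<I_k$ of integers with $e^{\max I_j}\le\beta e^{\min I_{j+1}}$. We can do this so that every pair outside a set $\mc E$ of measure less than $\ve$ has a good time in each $I_j$. Put $r=2e^{\max I_k}$ and
\[
W=\{n\in P\setminus\partial_rP:(xn,x'n)\notin\mc E\}.
\]

We choose balls in stages $j=k,k-1,\dots,1$. Let $W_j$ be the set of points of $W$ which lie outside the $(1+\beta)$-enlargements of all balls chosen at earlier stages. Each $m\in W_j$ is the center of a ball $B(m,e^s)$ with $s\in I_j$ good for $(xm,x'm)$. This ball lies in $P$ and misses the earlier balls. By Vitali's lemma we can choose finitely many disjoint balls of this kind with total volume at least $c\vol W_j$.

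All the chosen balls are disjoint, and $W_1\subset W_j$ for every $j$. Hence $ck\vol W_1\le\vol P$. Shrinking the balls by the factor $1-\beta$, we cover all of $W$ except for a set of volume at most $C\beta\vol P$. Let $f$ be the product of the maps given by Lemma \ref{lem:cutoff} for these balls.
\end{proof}

The properties required of the balls survive a small perturbation of their centers. We may therefore take the centers from a fixed countable set, and choose $f$ in a Borel way.

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

In case (i) the group $N$ is abelian or a real Heisenberg group, and Theorem \ref{th:flex} applies. In case (ii), Theorem \ref{th:yam} and Proposition \ref{prop:liouville} verify the hypotheses of Theorem \ref{th:rigid}. We now prove Theorem \ref{th:rigid}, assuming Theorem \ref{th:qi}.

\textbf{Outline of the proof:} By Corollary \ref{cor:all}, $\psi$ takes orbits to straight maps. We renormalize $\psi$ by $a_s$. The renormalized maps $\psi_s$ are then almost $N$-equivariant. Lemma \ref{lem:gap} shows that they are also almost $N^-$-equivariant (Claim A). Hence a subsequence converges to a $G$-equivariant map $\Psi$ (Claim B). A second use of Lemma \ref{lem:gap} puts $\psi(x)$ and $\Psi(x)$ on the same orbit (Claim C).

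\begin{proof}[Proof of Theorem \ref{th:rigid}]
Let $X_i=\Gamma_i\bs G$. The automorphism $\Phi$ of Corollary \ref{cor:all} extends to an automorphism $\Theta$ of $G$. Replacing $\Gamma_2$ by $\Theta^{-1}(\Gamma_2)$, we may assume that $\Phi$ is the identity. Thus, on an invariant conull set,
\begin{equation}\label{eq:dev}
\psi(xn)=\psi(x)\,n\,k(x,n),\qquad k(x,n)\in N,\quad |k(x,n)|\le C(1+|n|)^{1-\eta}.
\end{equation}
For $s\ge0$ put $\psi_s(x)=\psi(xa_{-s})a_s$. By \eqref{eq:density}, $(\psi_s)_*\mu_1\le C\mu_2$. By \eqref{eq:dev},
\begin{equation}\label{eq:Nequi}
\psi_s(xn)=\psi_s(x)\,n\,O(e^{-\eta s}),
\end{equation}
uniformly for $n$ in a compact set. Applying this to $\psi_{s+t}$ shows that $n\mapsto\psi_s(xn)$ is $t$-straight on every ball of radius $e^t$, $t\geq0$.

\medskip
\textbf{Claim A.} For every $\ve>0$ there is a neighborhood $\mc V$ of $e$ in $N^-$ such that, for all $g\in\mc V$ and all large $s$,
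\[
\psi_s(xg)=\psi_s(x)\,g\,O(e^{-\kappa s})
\]
outside a set of $x$ of measure at most $\ve$.

\textbf{Proof of Claim A.} For $n\in B(e,2e^s)$ put
\[
q(n)=a_s\,q_g(\delta_{e^{-s}}n)\,a_{-s},\qquad M(n)=\delta_{e^s}m_g(\delta_{e^{-s}}n).
\]
Then $q(e)=a_sga_{-s}$ and $nq(n)=q(e)M(n)$. The elements $q(n)$ tend to $e$ as $g\to e$, uniformly in $n$ and $s$. Also $a_{-t}q(n)a_t$ is bounded for $0\le t\le s$. Define
\[
y(n)=\psi(xn),\qquad y'(n)=\psi(xnq(n))\,q(n)^{-1}.
\]

We claim that $y'$ is $t$-straight on $B(m,e^t)$ whenever $0\le t\le s$ and $m\in B(e,e^s)$. For $n$ in this ball we have $xnq(n)=xmq(m)\,l$, where
\[
l=q(m)^{-1}m^{-1}n\,q(n)=M(m)^{-1}M(n)\in N .
\]
The first expression shows that $a_{-t}la_t$ is bounded, so $|l|\le Ce^t$. By \eqref{eq:dev},
\[
y'(n)=y'(m)\,m^{-1}n\cdot q(n)\,k\,q(n)^{-1},\qquad |k|\le Ce^{(1-\eta)t}.
\]
Conjugation by $a_{-t}$ turns the last factor into $O(e^{-\eta t})$. This proves straightness.

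Choose $(x,n)$ at random in $X_1\times B(e,e^s)$. For an integer $t\le s$, cover $B(e,e^s)$ by balls $B(m,e^t)$ with centers in it and bounded overlap. For each such ball, the hypothesis of Lemma \ref{lem:gap} on the injectivity radius fails for a set of $x$ of measure at most $Ce^{-ct}$, by \eqref{eq:density}. Hence the pair $y(n),y'(n)$ splits at time $t$ with probability at most $Ce^{-ct}$. Fix an integer $t_0$ such that these bounds, summed over $t\geq t_0$, give less than $\ve/2$.

As $q\to e$ in $G$, the map $x\mapsto\psi(xq)q^{-1}$ converges to $\psi$ in measure. For each fixed $n$, the point $xn$ has law $\mu_1$. So if $\mc V$ is small enough, then with probability at least $1-\ve/2$ we have $y'(n)=y(n)\exp Y$ with $\|Y\|\le1$ and $S(Y)\ge t_0$. By the previous paragraph, $S(Y)\ge s$ with probability at least $1-\ve$.

Thus, for all $x$ outside a set of measure $\ve$, there is $n\in B(e,e^s)$ for which \eqref{eq:close} gives $y'(n)a_s=y(n)a_s\,O(e^{-\kappa s})$. Both maps are $s$-straight on $B(e,e^s)$, so the same relation holds at $n=e$. Since $y(e)a_s=\psi_s(xa_s)$ and $y'(e)a_s=\psi_s(xa_sg)g^{-1}$, the claim follows.

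\medskip
\textbf{Claim B.} There are $s_i\to\infty$ and $g_0\in G$ such that $\psi_{s_i}$ converges in measure to a well defined map $\Psi(\Gamma_1g)=\Gamma_2g_0g$.

\textbf{Proof of Claim B.} Put
\[
\Delta_s(g)=\int\min\{1,d_{X_2}(\psi_s(xg),\psi_s(x)g)\}\,d\mu_1(x).
\]
By \eqref{eq:Nequi}, $\Delta_s\to0$ uniformly on compact subsets of $N$.

The same holds on a compact subset $\mc C$ of $N^-$. Given $\ve$, choose $t$ with $a_t\mc Ca_{-t}\subset\mc V$. Since $\psi_{s+t}(x)=\psi_s(xa_{-t})a_t$, Claim A gives $\Delta_{s+t}\le\ve+C_te^{-\kappa s}$ on $\mc C$.

We have $\Delta_s(gg')\le C_{g'}\Delta_s(g)+\Delta_s(g')$, with $C_{g'}$ locally bounded. Every compact subset of $G$ lies in a finite product of compact subsets of $N$ and $N^-$. Hence $\Delta_s\to0$ uniformly on compact subsets of $G$.

Let $h$ be a compactly supported Lipschitz function on $X_2$. For $g$ near $e$, the $L^1$ distance between $h\circ\psi_s$ and its right translate by $g$ is at most $C(\Delta_s(g)+d_G(g,e))$. By the Kolmogorov--Riesz criterion, $h\circ\psi_s$ converges in $L^1$ along some sequence $s\to\infty$, which can be extracted from any given one. The measures $(\psi_s)_*\mu_1$ are tight, so a diagonal argument gives $\psi_{s_i}\to\Psi$ in measure.

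The limit satisfies $\Psi(xg)=\Psi(x)g$ almost everywhere, for each $g$. By Fubini's theorem, $\Psi(\Gamma_1g)g^{-1}$ is almost everywhere equal to a constant $\Gamma_2g_0$. This proves the claim, and shows that $g_0\Gamma_1g_0^{-1}\subset\Gamma_2$.

\medskip
\textbf{Claim C.} $\psi(x)\in\Psi(x)N$ for almost every $x$.

\textbf{Proof of Claim C.} Apply Lemma \ref{lem:gap} to the maps $n\mapsto\Psi(xn)$ and $n\mapsto\psi_s(xn)$, and integrate over $x$. We find that the pair $\Psi(x),\psi_s(x)$ splits at time $t$ with probability at most $Ce^{-ct}$, uniformly in $s$. Choose $t_0$ so that the sum over $t\ge t_0$ is less than $1/4$.

For $s=s_i$ large, with probability at least $1/2$ we have $\psi_s(x)=\Psi(x)\exp Y$ with $\|Y\|\le1$ and $S(Y)\ge t_0$. So $S(Y)=\infty$ with positive probability, and then $\psi_s(x)\in\Psi(x)N$. This condition is $N$-invariant, so it holds almost everywhere. Finally, $\psi(x)=\psi_s(xa_s)a_{-s}$, and $a_s$ normalizes $N$ and commutes with $\Psi$. This proves the claim.

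\medskip
It remains to show that the finite covering $\Psi$ has degree one. Otherwise there are typical points $x\ne x'$ with $\Psi(x)=\Psi(x')$. They lie on different orbits, since $N$ acts freely on $\Psi(x)$. By Claim C, $\psi$ maps them into the same orbit, which contradicts Definition \ref{def:kak}. Hence $g_0\Gamma_1g_0^{-1}=\Gamma_2$.
\end{proof}

\section{Proof of Theorem \ref{th:qi}}\label{sec:qi}

\textbf{Outline of the proof:} We measure how far $F$ is from an affine map on balls of radius $R$. By (R1) this excess tends to $0$. If it did not decay like a power, we could magnify it and obtain a vector field which is not affine and grows slowly. The vector field is contact, because the quadratic term in the contact equation is negligible by Young's inequality. This contradicts (R2).

\medskip
Since $N$ is contractible and homogeneous, a quasi-isometry is at bounded distance from a map which is Lipschitz for the Riemannian metric, with bounds depending only on $K$. A bounded perturbation does not affect the theorem, because $d(bn,n)=|n^{-1}bn|\le C(1+|n|)^{1-1/\iota}$ for bounded $b$. After enlarging $K$, we may therefore work in the class $\mc F$ of $K$-quasi-isometries which are $K$-Lipschitz for the Riemannian metric.

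For $F\in\mc F$, $m\in N$ and $R\ge1$ put
\[
F_{m,R}(n)=\delta_{1/R}\big(F(m)^{-1}F(m\,\delta_Rn)\big).
\]
For a map $H:N\to N$ define
\[
\exc(H)=\inf_{\Phi\in\Aff(N)}\ \sup_{n\in B}\big\|\log\big(\Phi(n)^{-1}H(n)\big)\big\|,
\]
and put $E(R)=\sup\{\exc(F_{m,R}):F\in\mc F,\ m\in N\}$. The function $E$ is bounded.

By the Arzel\`a--Ascoli theorem, every sequence of maps $F_{m,R}$ with $R\to\infty$ has a subsequence converging locally uniformly to a bi-Lipschitz homeomorphism of $(N,d)$. By (R1) the limit is affine. Hence $E(R)\to0$. Moreover, for large $R$, the affine maps which approximate the $F_{m,R}$ to within $2E(R)$ lie in a fixed compact subset of $\Aff(N)$.

\begin{proposition}\label{prop:decay}
We have $E(R)\le CR^{-1/3}$ for all $R\geq1$.
\end{proposition}

We first show that this implies the theorem.

\begin{proof}[Proof of Theorem \ref{th:qi}]
For large $R$, choose an affine map which approximates $F_{m,R}$ on $B$ to within $CR^{-1/3}$. Since $F_{m,R}(e)=e$, its translation part has logarithm $O(R^{-1/3})$. Let $\Phi_{m,R}$ be its automorphism part and $L_{m,R}$ the restriction of $\Phi_{m,R}$ to $\mf n_1$.

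On $B(m,R)$, the abelianization of $F$ differs by $O(R^{2/3})$ from an affine function with linear part $L_{m,R}$. It follows that
\[
\|L_{m,R}-L_{m',R'}\|\le CR^{-1/3}\qquad\text{whenever } B(m,R)\subset B(m',R'),\ R'\le2R .
\]
Summing a geometric series, we find $L$, independent of $m$, with $\|L_{m,R}-L\|\le CR^{-1/3}$.

A graded automorphism depends polynomially on its restriction to $\mf n_1$, and the $\Phi_{m,R}$ lie in a compact set. So there is a graded automorphism $\Phi$ with $\|\Phi_{m,R}-\Phi\|\le CR^{-1/3}$. Therefore $\|\log(\Phi(n)^{-1}F_{m,R}(n))\|\le CR^{-1/3}$ on $B$, which gives
\[
d(\Phi(n),F_{m,R}(n))\le CR^{-1/(3\iota)}\qquad (n\in B).
\]
Apply $\delta_R$, with $R$ comparable to $1+|n|$, to obtain the theorem.
\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}

Suppose that $R^{1/3}E(R)$ is unbounded.

\medskip
\textbf{Step 1. Choice of scales.} For $k\in\mathbb N$, let $R_k$ realize the supremum of
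\[
\frac{R^{1/3}E(R)}{1+(R/k)^{2/3}}\qquad(R\ge1)
\]
up to a factor $2$, and put $\ve_k=E(R_k)$. The supremum is finite, and it tends to infinity with $k$. Hence $R_k^{1/3}\ve_k\to\infty$, so $R_k\to\infty$ and $\ve_k\to0$. The choice of $R_k$ also gives
\begin{equation}\label{eq:doubling}
E(\rho R_k)\le2\ve_k\max(\rho,\rho^{-1})^{1/3}\qquad\text{for all }\rho\ge1/R_k .
\end{equation}

Choose $F\in\mc F$ and $m\in N$, depending on $k$, with $\exc(F_{m,R_k})\ge\ve_k/2$. Compose $F_{m,R_k}$ with the inverse of an affine map which approximates it to within $2\ve_k$, and call the result $H_k$. Write
\[
H_k(n)=n\exp v_k(n).
\]
The affine maps used lie in a compact set. Therefore
\begin{equation}\label{eq:excH}
\sup_B\|v_k\|\le C\ve_k,\qquad \exc(H_k)\ge c\,\ve_k .
\end{equation}

Fix $\rho\ge1$. By \eqref{eq:doubling} there is an affine map $\Phi_{k,\rho}$ such that
\[
\big\|\delta_{1/\rho}\log\big(\Phi_{k,\rho}(n)^{-1}H_k(n)\big)\big\|\le C\ve_k\rho^{1/3}\qquad\text{on }B(e,\rho),
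\]
with $C$ independent of $\rho$. On $B$ this map is within $O_\rho(\ve_k)$ of the identity. So $\Phi_{k,\rho}=\exp(\ve_k\xi_{k,\rho})$, where the affine field $\xi_{k,\rho}$ is bounded as $k\to\infty$. It follows that the fields $w_k=v_k/\ve_k$ are locally uniformly bounded, and that
\begin{equation}\label{eq:growth}
\sup_{B(e,\rho)}\big\|\delta_{1/\rho}(w_k-\xi_{k,\rho})\big\|\le C\rho^{1/3}+O_\rho(\ve_k).
\end{equation}

\textbf{Step 2. The contact equation.} In Steps 2 and 3 we work on a fixed large ball, on which all constants may depend. Let $X\in\mf n_1$ be a unit vector. Denote the component of $v_k$ in $\mf n_1$ by $v_k^1$, and let $\pi$ be the projection of $\mf n$ onto the sum of the other layers.

The derivative of $H_k$ along $X$, in the left invariant frame, is almost everywhere
\[
\omega=e^{-\ad v_k}X+\frac{1-e^{-\ad v_k}}{\ad v_k}\,Xv_k .
\]
The derivative of $F$ is bounded, and rescaling multiplies its block $\mf n_1\to\mf n_j$ by $R_k^{1-j}$. Hence $\omega=O(1)$ and $\pi\omega=O(R_k^{-1})=o(\ve_k)$.

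Since $v_k=O(\ve_k)$, the first bound gives $Xv_k=O(1)$. The second then gives
\begin{equation}\label{eq:vertical}
\pi(Xv_k)=O(\ve_k).
\end{equation}
Now expand $\omega$ to second order. By \eqref{eq:vertical}, we may replace $[v_k,Xv_k]$ by $[v_k,Xv_k^1]$ at a cost $O(\ve_k^2)$. We obtain
\begin{equation}\label{eq:pde}
\pi\big(Xv_k+[X,v_k]\big)=\tfrac12[v_k,Xv^1_k]+o(\ve_k),
\end{equation}
with a uniform error term. Pointwise, the bracket on the right is only $O(\ve_k)$. The next step shows that it is negligible in the weak sense.

\medskip
\textbf{Step 3. H\"older estimates.} Consider $v^1_k$ along a horizontal line $t\mapsto n\exp(tX)$. The abelianization of an affine map is an affine function of $t$. So for $1/R_k\le h\le1$, the second differences of $v_k^1$ with step $h$ are at most
\[
Ch\,E(hR_k)\le C\ve_kh^{2/3},
\]
by \eqref{eq:doubling}. For $h\le1/R_k$ they are at most $Ch\le Ch^{2/3}R_k^{-1/3}\le C\ve_kh^{2/3}$, because $Xv_k=O(1)$.

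A function of one variable which is bounded by $C\ve_k$ and satisfies these estimates has $\frac23$-H\"older norm $O(\ve_k)$. The other components of $v_k$ are $O(\ve_k)$-Lipschitz along the line, by \eqref{eq:vertical}. Thus $v_k$ has $\frac23$-H\"older norm $O(\ve_k)$ along all horizontal lines.

Two points at distance $h$ can be joined by boundedly many horizontal segments of length $O(h)$. So the $w_k$ are equicontinuous. After passing to a subsequence, they converge locally uniformly to a field $w$.

Young's inequality \cite{You} states that, on a bounded interval and for $\gamma>\frac12$,
\[
\Big|\int f\,dg\Big|\le C\|f\|_{C^\gamma}\|g\|_{C^\gamma}.
\]
Let $\varphi$ be a test function on $N$. Applying the inequality on each line in the direction $X$, and integrating over the lines, we get
\[
\int_N\varphi\,[v_k,Xv^1_k]\,d\vol=O(\ve_k^2).
\]
Dividing \eqref{eq:pde} by $\ve_k$, we see that $w$ satisfies \eqref{eq:contact} in the sense of distributions.

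\medskip
\textbf{Step 4. Conclusion.} By (R2), $w=\xi+\sum_{j\ge1}w^{(j)}$, where $\xi$ is affine and $w^{(j)}$ is homogeneous of degree $j$. Let $k\to\infty$ in \eqref{eq:growth}. We find that on $B$ the field
\[
\sum_{j\ge1}\rho^jw^{(j)}
\]
is within $C\rho^{1/3}$ of the space of affine fields, for every $\rho\geq1$. Letting $\rho\to\infty$ shows that every $w^{(j)}$ vanishes.

So $w$ is affine. Then $H_k$ is within $o(\ve_k)$ of the affine map $\exp(\ve_kw)$ on $B$. This contradicts \eqref{eq:excH} and proves the proposition. \qed

\section{Proof of Theorem \ref{th:flex}}\label{sec:flex}

\textbf{Outline of the proof:} We introduce a compact space of joinings in which the two orbits are related by a bi-Lipschitz map. Proposition \ref{prop:dense} says that such a joining can be perturbed so that the first coordinate almost determines the rest. The perturbation tiles the orbits in $X_1$ and copies one model pair of orbits onto every tile, using Lemma \ref{lem:match} once in each space. By symmetry and Baire's theorem, a generic joining is the graph of an equivalence.

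\medskip
Put $X_i=\Gamma_i\bs G_i$ and fix $K>1$. Let $\mc B$ be the compact metrizable space of $K$-bi-Lipschitz homeomorphisms of the Riemannian manifold $N$ which fix $e$. The group $N$ acts on $\Omega=X_1\times X_2\times\mc B$ by
\[
(x,y,F)\,n=\big(xn,\ yF(n),\ F(n)^{-1}F(n\,\cdot)\big).
\]

A \emph{layer} is a Borel family of block maps $f_\xi$, $\xi\in X_1\times X_2$, of a common size and cost. We require that $f_{\xi n}(m)=n^{-1}f_\xi(nm)$ for the diagonal action, and that the blocks transform in the same way. A \emph{chain} is a finite composition of layers whose costs $\ve_i$ satisfy $\prod(1+\ve_i)<K$. The inverse of a chain is a chain.

For a chain $f$ and $\xi=(x,y)$, put
\[
\omega_f(\xi)=\big(x,\ yf_\xi(e),\ f_\xi(e)^{-1}f_\xi\big)\in\Omega .
\]
This map is equivariant. Hence the image $\rho_f$ of $\mu_1\times\mu_2$ is an ergodic invariant measure. A change of variables along orbits gives
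\begin{equation}\label{eq:transport}
\int h\big(\xi f_\xi(e)\big)\Jac f_\xi(e)\,d(\mu_1\times\mu_2)=\int h\,d(\mu_1\times\mu_2)
\end{equation}
for every bounded Borel $h$.

So $\rho_f$ belongs to the set $\mc K$ of invariant probability measures whose first marginal is $\mu_1$ and whose second marginal lies between $K^{-\dim N}\mu_2$ and $K^{\dim N}\mu_2$. This set is convex and weakly compact. Let $\mc J=\mc J(X_1,X_2)\subset\mc K$ be the closure of the set of all $\rho_f$.

The construction is symmetric in the two spaces. For $\omega=(x,y,F)$ put $\check\omega=(y,x,F^{-1})$. Let $\check\rho$ be the image under this map of the measure $\Jac F(e)\,d\rho$. By \eqref{eq:transport}, $\check\rho_f$ is the measure attached to the chain $f^{-1}$, with $X_1$ and $X_2$ exchanged. If $\chi\in C_c(N)$ has integral one, the invariance of $\rho$ gives
\[
\int h\,d\check\rho=\int_\Omega\int_N\chi(F^{-1}(n))\,h(\check\omega n)\,d\vol(n)\,d\rho(\omega).
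\]
So $\rho\mapsto\check\rho$ is continuous. It is therefore a homeomorphism from $\mc J(X_1,X_2)$ onto $\mc J(X_2,X_1)$.

Fix a bounded Lipschitz injection $\Xi:X_2\times\mc B\to\ell^1$. For $\theta>0$, let $\mc O_\theta$ be the set of $\rho\in\mc J$ such that
\[
\int\|\Xi(y,F)-b(x)\|\,d\rho<\theta
\]
for some bounded Borel map $b:X_1\to\ell^1$. We may take $b$ continuous, since the first marginal is fixed. So $\mc O_\theta$ is open.

\begin{proposition}\label{prop:dense}
Each $\mc O_\theta$ is dense in $\mc J$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:flex}]
Apply Proposition \ref{prop:dense} to both $\mc J(X_1,X_2)$ and $\mc J(X_2,X_1)$. By Baire's theorem there is $\rho$ such that both $\rho$ and $\check\rho$ lie in all the corresponding sets $\mc O_\theta$.

For this $\rho$, the pair $(y,F)$ is almost surely a Borel function of $x$, and $(x,F)$ is almost surely a Borel function of $y$. The two projections of $\Omega$ are equivariant, for the actions with parameters $n$ and $F(n)$ respectively. These two actions have the same orbits. Hence both projections are injective on an invariant conull set \cite[Proposition B.5]{Zim}. The resulting map $x\mapsto y$ is a Kakutani equivalence with $F_x=F$.
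\end{proof}

\subsection{Proof of Proposition \ref{prop:dense}}

It is enough to approximate $\rho_f$, for a chain $f$. Let $\ve$ be so small that adding two layers of cost $\ve$ to $f$ still gives a chain. Let $r$ be at least the sizes given by Lemma \ref{lem:match} for $X_1$ and $X_2$. Let $R$ be much larger than $r$ and than the sizes of the layers of $f$. Below, $o(1)$ refers to letting $R\to\infty$ and then $\ve\to0$.

\medskip
\textbf{Tiles.} Choose a Borel set $\mc C\subset X_1$ which meets almost every orbit in a maximal $R$-separated set \cite{Kec,Slu}, and give it a Borel linear order. Assign each point of an orbit to the first point of $\mc C$ within distance $R$ of it. This divides the orbit into tiles $zP(z)$, where $z\in\mc C$ and $P(z)\subset B(e,R)$.

Suppose that a point $x$ lies within distance $t\le R$ of another tile. Then some point of $\mc C$ has distance between $R-t$ and $R+t$ from $x$. The intensity of $\mc C$ is $O(R^{-Q})$, and this shell has volume $O(tR^{Q-1})$. So such points $x$ have measure $O(t/R)$.

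\medskip
\textbf{The new chain.} Fix a \emph{model} $\xi_*=(x_*,y_*)\in X_1\times X_2$. Given $(x,y)$, write $x=zn$ with $z\in\mc C$ and $n\in P=P(z)$, and put $y_z=yn^{-1}$. In the coordinates centered at $z$, we define three maps supported in $P$.
\begin{itemize}
\item The map $g$ is given by Lemma \ref{lem:match} for the pair $(z,x_*)$, so that $x_*g(m)$ is usually close to $zm$.
\item The map $f_*$ is obtained from $f_{\xi_*}$ by deleting, in each layer, the blocks which are not supported in $P$.
\item The map $h$ is given by Lemma \ref{lem:match} for the pair $(y_*,y_z)$, so that $y_zh(m)$ is usually close to $y_*m$.
\end{itemize}
On the tile put $f'=h\circ f_*\circ g$. All blocks are supported inside tiles, so this defines a chain $f'$, which depends on the model. We have
\[
\omega_{f'}(x,y)=\big(zn,\ y_zf'(n),\ f'(n)^{-1}f'(n\,\cdot)\big).
\]
We compare it with the point
\[
\omega_*=\omega_f(\xi_*)\,g(n)=\big(x_*g(n),\ y_*f_{\xi_*}(g(n)),\ f_{\xi_*}(g(n))^{-1}f_{\xi_*}(g(n)\,\cdot)\big).
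\]
For a fixed model, $\omega_*$ is a function of $x$ alone.

\medskip
\textbf{The two points are close.} Choose $(x,y)$ and $\xi_*$ independently, with law $\mu_1\times\mu_2$. Then $(zn,x_*n)$ has law $\mu_1\times\mu_1$, and $(y_*n,y_zn)$ has law $\mu_2\times\mu_2$.

Integrate the estimate of Lemma \ref{lem:match} over the tiles. It shows that each of $g$ and $h$ fails to match, to within $\ve$, on a set of probability $o(1)$. The map $f_*\circ g$ preserves $P$ and has Jacobian bounded above and below. So the preimage under it of the set where $h$ fails also has probability $o(1)$.

With probability $1-o(1)$, the point $g(n)$ is so far from the boundary of the tile that $f_*=f_{\xi_*}$ on a ball of radius $1/\ve$ around it. Finally, the derivatives of $g$ and $h$ are within $\ve$ of $I$. After recentering at any point, these maps therefore tend to the identity locally uniformly as $\ve\to0$.

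These three observations show that the distance between $\omega_{f'}(x,y)$ and $\omega_*$ tends to $0$ in probability. In particular, taking $b(x)$ to be the value of $\Xi$ at the last two coordinates of $\omega_*$, we see that $\rho_{f'}\in\mc O_\theta$ for all models outside a set of measure $o(1)$.

\medskip
\textbf{The two joinings are close.} Let $\varphi$ be a bounded Lipschitz function on $\Omega$. Since $g$ preserves $P$ and has Jacobian $1+O(\ve)$,
\[
\int_P\varphi\big(\omega_f(\xi_*)g(m)\big)\,d\vol(m)=\int_P\varphi\big(\omega_f(\xi_*)m\big)\,d\vol(m)+O(\ve\vol P).
\]
By invariance, the average of the integral on the right over the model is $\vol P\int\varphi\,d\rho_f$. Integrate over the tiles and use the previous step. We find that the average of the measures $\rho_{f'}$ over the model converges weakly to $\rho_f$.

The measure $\rho_f$ is ergodic, so it is an extreme point of $\mc K$. If the barycenters of probability measures on a compact convex set converge to an extreme point, then the measures converge to the point mass there. Hence $\rho_{f'}$ lies in any prescribed neighborhood of $\rho_f$, for all models outside a set of measure $o(1)$. Some model therefore has both required properties. \qed

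\appendix
\section{Proof of Proposition \ref{prop:liouville}}

In rank one, $N$ is a quaternionic or octonionic Heisenberg group. Pansu \cite{Pan} proved that all quasiconformal homeomorphisms of these groups are affine. So assume that $G$ has real rank at least two.

Let $F$ be a bi-Lipschitz homeomorphism of $(N,d)$. By Pansu's differentiability theorem \cite{Pan}, $F$ has almost everywhere a differential $DF(n)$, which is a graded automorphism and is bounded. Write $F=\exp(F_1+F_2+\cdots)$ with $F_j\in\mf n_j$. Horizontal lines are mapped to horizontal curves. So for $X\in\mf n_1$ we have, in the sense of distributions,
\begin{equation}\label{eq:horizontal}
XF_1=DF(X),\qquad XF_2=\tfrac12[F_1,XF_1].
\end{equation}

The space $\mf n_1$ is the sum of the simple restricted root spaces $\mf g_\alpha$. By Theorem \ref{th:yam}, a graded automorphism of $N$ extends to a graded automorphism of $\mf g$. It normalizes the split center of $\mf g_0$. Hence it permutes the spaces $\mf g_\alpha$, through an automorphism of the restricted Dynkin diagram.

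\begin{lemma}\label{lem:orbits}
After composing $F$ with an automorphism, we can partition the simple roots into at least two classes so that:
\begin{enumerate}[(a)]
\item for each class, the sum of its root spaces is preserved by $DF$ almost everywhere;
\item every simple root is joined in the diagram to a root of another class.
\end{enumerate}
\end{lemma}

\begin{proof}
If the diagram is not of type $A_2$, its automorphism group is not transitive, and we take its orbits as the classes. Since the diagram is connected, each orbit contains a root joined to another orbit. By symmetry this holds for every root of the orbit.

In type $A_2$ the algebra is $\mf{sl}(3,\mathbb H)$ or $\mf e_6^{-26}$. Then $\mf n_1=V\oplus W$, where $V$ and $W$ are abelian copies of the quaternions or the octonions, and the bracket $V\times W\to\mf n_2$ is multiplication. An automorphism preserving $V$ and $W$ is an autotopy of this algebra. So it acts on $V$ and $W$ by orientation preserving similarities (see \cite[\S3.2]{SV} for the octonions).

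Let $A$ be the set where $DF$ preserves $V$ and $W$. Off $A$, it exchanges them. Consider the $V$-component of $F_1$ on a typical coset $n\exp V$. This is a Lipschitz map between Euclidean spaces of the same dimension. Its derivative is a positive multiple of a rotation on $A$, and it vanishes off $A$. By Reshetnyak's theorem \cite{Res}, such a map is constant or has nonzero Jacobian almost everywhere.

So $A$ is invariant, up to null sets, under right translation by $\exp V$. In the same way it is invariant under $\exp W$. Hence $A$ is null or conull. Composing with an automorphism if necessary, we may assume that it is conull. We take each of the two roots as a class.
\end{proof}

We shall use the following observation three times. Let $X,Y\in\mf n_1$, and let $f$ be a function with $Y^2f=0$. Since $(\ad Y)^\iota X=0$,
\begin{equation}\label{eq:poly}
Y^{\iota+1}Xf=\sum_{j}\binom{\iota+1}{j}\big((\ad Y)^jX\big)\,Y^{\iota+1-j}f=0 .
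\end{equation}
So, if $Xf$ is locally integrable, it is a polynomial along almost every line $t\mapsto n\exp(tY)$. If it is also bounded, then $YXf=0$.

Let $V$ be the sum of the root spaces of one class, and $W$ the sum of the other simple root spaces. Write $F_1=F_V+F_W$, and fix $Y\in V$.

By \eqref{eq:horizontal} and Lemma \ref{lem:orbits}(a), $YF_W=0$. The first use of \eqref{eq:poly} gives
\begin{equation}\label{eq:FW}
YXF_W=0\qquad\text{for all }X\in\mf n_1 .
\end{equation}

Comparing roots, we see that $\mf n_2=[V,V]\oplus[V,W]\oplus[W,W]$. Let $F'$ be the $[V,W]$-component of $F_2$ plus $\frac12[F_V,F_W]$. By \eqref{eq:horizontal},
\[
YF'=0,\qquad XF'=[F_V,XF_W]\quad\text{for }X\in W .
\]
The second use of \eqref{eq:poly} shows that $[F_V,XF_W]$ is a polynomial along almost every $Y$-line. Along such a line $XF_W$ is constant, by \eqref{eq:FW}, and $F_V$ is Lipschitz. So the polynomial has degree at most one. As $X$ runs through a basis of $W$, so does $XF_W$. Hence $[F_V,X']$ is an affine function along the line, for every $X'\in W$.

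If $\alpha$ and $\beta$ are joined in the diagram, then no nonzero element of $\mf g_\alpha$ commutes with $\mf g_\beta$, by the representation theory of $\mf{sl}(2,\R)$. By Lemma \ref{lem:orbits}(b), no nonzero element of $V$ commutes with $W$. It follows that $F_V$ itself is affine along almost every $Y$-line, that is, $Y^2F_V=0$. The third use of \eqref{eq:poly} gives $YXF_V=0$ for all $X\in\mf n_1$.

Together with \eqref{eq:FW}, this shows that $DF|_{\mf n_1}$ is annihilated by every $Y\in V$. This holds for each class, and $\mf n_1$ generates $\mf n$. So $DF$ is almost everywhere equal to a constant $\Phi$. Then $\Phi^{-1}\circ F$ commutes with the right translations by $\exp\mf n_1$, and is therefore a left translation. Hence $F$ is affine. \qed

\end{document}
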